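\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Mp}{\mathrm{Mp}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}
\newcommand{\bn}{\mathbf n}\newcommand{\ba}{\mathbf a}\newcommand{\br}{\mathbf r}\newcommand{\be}{\mathbf e}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The optimal mean square rate of mass equidistribution for Saito--Kurokawa lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

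\begin{abstract}
We prove unconditionally that the mass of a Saito--Kurokawa lift on $\Sp_4(\Z)$ equidistributes at the rate $k^{-1+\eps}$ in mean square over the lifts of weight about $k$, and that the exponent $1$ is best possible. The same argument gives a power saving for each individual lift. In particular, the equidistribution theorem of J\"a\"asaari, Lester and Saha holds without the Generalized Riemann Hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Holowinsky and Soundararajan \cite{HS} proved that the mass of a holomorphic Hecke eigenform of weight $k$ equidistributes on the modular surface as $k\to\infty$. The true speed of convergence is known on average. By work of Luo and Sarnak \cite{LS1,LS2}, it is $k^{-1/2+o(1)}$ in mean square over the eigenforms of weight about $k$. We study the corresponding question in degree two.

Let $Y_2=\Sp_4(\Z)\backslash\mathbb H_2$, and let $\mu$ be the probability measure on $Y_2$ proportional to $(\det Y)^{-3}dX\,dY$. For a Siegel cusp form $F$ of weight $k$ and a bounded function $\phi$, put
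\[
D_F(\phi)=\frac1{\|F\|^2}\int_{Y_2}\phi(Z)|F(Z)|^2(\det Y)^k\,d\mu-\int_{Y_2}\phi\,d\mu .
\]
It is conjectured that $D_F(\phi)\to0$ along Hecke eigenforms of growing weight, for every bounded continuous $\phi$; see \cite{CL} and \cite[Conjecture 1.1]{JLS}. J\"a\"asaari, Lester and Saha \cite[Theorem 1.2]{JLS} proved this for Saito--Kurokawa lifts under the Generalized Riemann Hypothesis (GRH). Their argument saves a small power of $\log k$. For a Poincar\'e series of non-zero index it gives $D_F(\phi)\ll(\log k)^{-1/28+\eps}$.

\subsection{Results}
For even $k$, let $\cF_k$ be the set of Saito--Kurokawa lifts of weight $k$ that are Hecke eigenforms, taken up to scalars. It has $k/6+O(1)$ elements. Thus $\cF(K)=\bigcup_{K\le k\le2K}\cF_k$ has $\asymp K^2$ elements. Our main result determines the exponent in the mean square rate of equidistribution. Like everything in this paper, it is unconditional.

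\begin{thm}\label{t:main}
\textup{(i)} For every $\phi\in C_c^\infty(Y_2)$ and $\eps>0$,
\[
\frac1{|\cF(K)|}\sum_{F\in\cF(K)}|D_F(\phi)|^2\ll_{\phi,\eps}K^{-2+\eps}.
\]
\textup{(ii)} There is a function $\phi_0\in C_c^\infty(Y_2)$ such that for all large $K$,
\[
\frac1{|\cF(K)|}\sum_{F\in\cF(K)}|D_F(\phi_0)|\gg K^{-1}.
\]
In particular the exponent in \textup{(i)} cannot be improved.
\end{thm}

By (i), at most $O(K^{2\vartheta+\eps})$ lifts in $\cF(K)$ have $|D_F(\phi)|>K^{-\vartheta}$. So for almost all weights $k$, every lift of weight $k$ satisfies $D_F(\phi)\ll k^{-1/2+\eps}$. For small $\vartheta$ our method leaves no exceptions.

\begin{thm}\label{t:each}
There is an absolute constant $\delta>0$ such that $D_F(\phi)\ll_\phi k^{-\delta}$ for all $\phi\in C_c^\infty(Y_2)$ and all $F\in\cF_k$. Consequently $D_F(\phi)\to0$ as $k\to\infty$ for every bounded continuous $\phi$.
\end{thm}

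One exceptional set serves for all test functions.

\begin{cor}\label{c:density}
There is a set of Saito--Kurokawa lifts of density one along which $D_F(\phi)\ll_{\phi,\eps}k^{-1+\eps}$ for every $\phi\in C_c^\infty(Y_2)$ and every $\eps>0$.
\end{cor}

\begin{rem}
We do not obtain the rate $k^{-1+\eps}$ for every lift, nor an asymptotic formula in Theorem \ref{t:main}. The former should be very hard. By \cite{KS}, the integral of the degenerate Klingen Eisenstein series on its unitary axis against the normalized mass of $F$ has size $\asymp_t k^{-1}|L(\frac12+it,\pi_F)|$ for $t\neq0$. Here $\pi_F$ is generated by the eigenform of weight $2k-2$ that lifts to $F$. For that (unbounded) test function, the individual rate $k^{-1+\eps}$ is the Lindel\"of hypothesis in the weight aspect.
\end{rem}

\subsection{Overview of the proof}
The form $F$ is the theta lift of a form $f$ of weight $k-\frac12$. By the seesaw identity, the integral of $\phi$ against the mass of $F$ is a period of the theta lift of $\phi$ to $\Mp_4$. The period is taken against $f\otimes\bar f$ on $H=\Mp_2\times\Mp_2$. We never evaluate it. Instead we choose one Schwartz function which detects all weights $K\le k\le2K$ at once, and which is the translate of a bounded vector by a split element $g_K\in\Mp_4(\R)$. The problem becomes that of estimating
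\[
K^{1/2}\int_{[H]}\Theta(hg_K)\overline{A_F(h)}\,dh .
\]
Here the $A_F$ are pairwise orthogonal of norm $\asymp K^{-1/2}$, and $\Theta$ does not depend on $F$.

If $\Theta$ were bounded, Bessel's inequality would bound the sum of the squares of these periods by $O(1)$. It is not bounded, but its growth comes only from the degenerate terms of the theta series. We write $\Theta=P+E_1+E_2$, where $P$ is bounded and $E_1$, $E_2$ are sums over rational lines and over rational Lagrangian planes.
\begin{itemize}
\item For $P$ we use Bessel's inequality. The equidistribution of $[H]g_K$ shows in addition that no single weight carries much of the norm of $P$. This is the source of Theorem \ref{t:each}.
\item The period of $E_2$ is a doubling integral. It gives the main term, with an error of size $K^{-1}|L(\frac12+it,\pi_F)|$.
\item The period of $E_1$ unfolds to sums like $K^{-1}\sum_{|d|\ll K^2}\beta(d)L(\frac12,\pi_F\otimes\chi_d)$, where $\beta(d)$ has size $|d|^{-3/4}$ on average. The spectral and quadratic large sieves, combined with the automorphy of $\beta$, are exactly strong enough to treat these.
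\end{itemize}
The lower bound is separate. It comes from the matrices $T$ with $\det T=\det(T+S)$ in the shifted convolution sum attached to a Poincar\'e series of index $S$.

\subsection{Comparison with other work}
The closest earlier work is \cite{JLS}. There the shifted convolution sums of Fourier coefficients of $F$ are bounded with absolute values inside, by moments of $L$-functions. We use these sums only for the lower bound. Cogdell and Luo \cite{CL} studied the mass averaged over the whole space of Siegel cusp forms. Blomer and Corbett \cite{BC} evaluated a restriction norm on average over our family, and they also combine the two large sieves. De Faveri and Shem-Tov \cite{dFS} proved equidistribution, without a rate, for the analogous lifts on hyperbolic $4$-manifolds. They use measure rigidity, which is not available in the weight aspect.

Several ideas below come from elsewhere. Seesaw identities were applied to quantum variance by Nelson \cite{Ne}. Bounding a mean square of periods by Bessel's inequality for one test vector is the method of Bernstein and Reznikov \cite{BR}. The use of microlocalized vectors and of equidistribution to estimate periods follows Venkatesh \cite{Ve} and Nelson--Venkatesh \cite{NV}. Our decomposition of $\Theta$ is a smooth variant of Arthur's truncation.

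\subsection{Plan for the paper}
Section \ref{s:theta} constructs the test vector. Section \ref{s:red} reduces the upper bounds to three propositions, which are proved in Sections \ref{s:P}, \ref{s:E2} and \ref{s:E1}. Section \ref{s:lower} proves Theorem \ref{t:main}(ii).

\subsection{Notation}
Throughout, $K$ is large and $F\in\cF(K)$ has weight $k$. The exponent $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eps$, on the test function, and on any exponent that is declared arbitrary, but not on $K$ or $F$. The $C_i$ are positive absolute constants.

We write $e(x)=e^{2\pi ix}$, and $n\sim N$ for $N<n\le2N$. The letter $d$ denotes a negative fundamental discriminant. The set of semi-integral symmetric $2\times2$ matrices is $\Lambda_2$. All $L$-functions are finite parts with centre $\frac12$, and $\lambda_F(n)$ are the normalized Hecke eigenvalues of $\pi_F$.

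In $H_1=\Mp_2(\R)$ we let $\bn(x)$, $\ba(y)$, $\br(\theta)$ be the one-parameter subgroups covering $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $\mathrm{diag}(y^{1/2},y^{-1/2})$ and the rotations. Derivatives of a function on a group are taken on the right. Arithmetic quotients carry their invariant probability measures.

\section{Theta kernels}\label{s:theta}

\subsection{Saito--Kurokawa lifts as theta lifts}
Let $V=\R\oplus M_2^{\rm Sym}(\R)\oplus\R$, with $q(a,T,b)=\det T-ab$ and $(x,x)=2q(x)$. The integral points form an even lattice $L$, of index two in its dual $L'=\Z\oplus\Lambda_2\oplus\Z$. The identity component of $\mathrm O(V)$ is $G=\Sp_4(\R)/\{\pm1\}$, and the stabilizer of $L$ in $G$ is $\Gamma=\Sp_4(\Z)/\{\pm1\}$. Choose a basis $e_1,\dots,e_5$ in which $(x,x)=x_1^2+x_2^2-x_3^2-x_4^2-x_5^2$ and the stabilizer of $iI_2$ is $\mathrm{SO}(2)\times\mathrm{SO}(3)$. Let $|x|$ be the Euclidean norm.

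The Weil representation $\omega$ of $G\times H_1$ on $\cS(V)$ satisfies
\[
(\omega(g,\bn(u)\ba(y))\Phi)(x)=y^{5/4}e(uq(x))\Phi(\sqrt y\,g^{-1}x).
\]
The theta function $\theta(g,h;\Phi)=\sum_{x\in L'}(\omega(g,h)\Phi)(x)\be_x$ takes values in $\C[L'/L]=\C^2$. It transforms on the left under $\Mp_2(\Z)$ by a unitary representation $\rho$. Let $\cH$ be the Hilbert space of square-integrable functions $H_1\to\C^2$ with this transformation law. For $u\in\cH$ write
\[
u(\bn(x)\ba(y))=\sum_{m\in\Z\cup(\Z-\frac14)}u_m(y)e(mx)\be_m,
\]
where $\be_m=\be_\xi$ for any $\xi\in L'$ with $q(\xi)=m$.

Put $\kappa=k-\frac12$. By \cite[\S\S5--6]{EZ}, $F$ is the Maass lift of a holomorphic cuspidal Hecke eigenform $f\in\cH$ of weight $\kappa$. We take $f$ of norm one with real coefficients, and write
\[
f_m(y)=c_F(m)m^{-1/2}W(my),\qquad W(y)=\Gamma(\kappa)^{-1/2}(4\pi y)^{\kappa/2}e^{-2\pi y}.
\]
Then $\int_0^\infty W(y)^2dy/y=1$, and the Fourier coefficients of $F$ are
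\begin{equation}\label{e:maass}
\frac{(4\pi)^{\kappa/2}}{\Gamma(\kappa)^{1/2}}(\det T)^{\frac k2-\frac34}R_F(T),\qquad R_F(T)=\sum_{j:\ T\in j\Lambda_2}\sqrt j\,c_F\Big(\frac{\det T}{j^2}\Big).
\end{equation}
In this normalization the formulas of Kohnen--Skoruppa \cite{KS} and Kohnen--Zagier \cite{KZ} (see also \cite[\S3.2]{JLS}) read
\begin{gather}
\|F\|^2=C_1(4\pi)^{-k}\Gamma(k)L(\tfrac32,\pi_F),\label{e:norm}\\
c_F\Big(\frac{|d|}4\Big)^2=C_2\frac{L(\frac12,\pi_F\otimes\chi_d)}{L(1,\mathrm{sym}^2\pi_F)},\qquad
c_F\Big(\frac{l^2|d|}4\Big)=c_F\Big(\frac{|d|}4\Big)\sum_{rv=l}\frac{\mu(r)\chi_d(r)}{\sqrt r}\lambda_F(v).\label{e:KZ}
\end{gather}
We have $L(\frac32,\pi_F)\asymp1$ by Deligne's bound, and $L(1,\mathrm{sym}^2\pi_F)=k^{o(1)}$ by \cite{HL}.

Let $f=f_0,f_1,f_2,\dots$ be an orthonormal basis of the discrete series generated by $f$, with $f_j$ of weight $\kappa+2j$. (The subscript $j$ will always refer to this basis.) For $u$ in this representation put $\theta(u,\Phi)(g)=\langle\theta(g,\cdot\,;\Phi),u\rangle$. The unit vector
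\[
\Phi_l(x)=2^{5/4}(2\pi)^{l/2}(l!)^{-1/2}(x_1+ix_2)^le^{-\pi|x|^2}
\]
has weight $l-\frac12$, so $\theta(f_j,\Phi_l)=0$ unless $l=k+2j$. The Fourier expansion of the theta lift (\cite{Od}, \cite[Theorem 14.3]{Bo}) gives
\begin{equation}\label{e:oda}
|\theta(f,\Phi_k)(g)|^2=C_3\frac{(4\pi)^k}{k!}(\det Y)^k|F(Z)|^2,\qquad Z=g\cdot iI_2 .
\end{equation}
The constant can be read off by lifting a Poincar\'e series and applying the Lipschitz formula.

The global theta lift of the representation generated by $f$ is cuspidal \cite{PS}, so the Rallis inner product formula \cite[Theorem 1.3]{GQT} applies. It states that $\|\theta(u,\Phi)\|^2$ equals the doubling zeta integral at the Siegel--Weil point:
\begin{equation}\label{e:rallis}
\int_{\Gamma\backslash G}|\theta(u,\Phi)|^2=Z_F(0)\int_{\SL_2(\R)}\langle\omega(h)\Phi,\Phi\rangle\overline{\langle hu,u\rangle}\,dh .
\end{equation}
Here $Z_F(s)$ is the non-archimedean part of that integral, with the Siegel--Weil point placed at $s=0$. It does not depend on $u$ or $\Phi$. The adelic quotient of $\mathrm O(V)$ reduces to $\Gamma\backslash G$ because $L$ is alone in its genus and $\mathrm O(L)$ meets every component of $\mathrm O(V)$.

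\begin{lem}\label{l:norms}
We have $\|\theta(f,\Phi_k)\|^2\asymp k^{-1}$ and $\sum_{j\ge1}\|\theta(f_j,\Phi_{k+2j})\|^2\ll k^{-2}$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{e:norm} and \eqref{e:oda}. For $(u,\Phi)=(f,\Phi_k)$, the matrix coefficients in \eqref{e:rallis} at $\ba(e^{2t})$ are $(\cosh t)^{-k-5/2}$ and $(\cosh t)^{-\kappa}$. So the integral is $\asymp1/k$, and $Z_F(0)\asymp1$. The formal degree is $\asymp k$. Schur orthogonality and \eqref{e:rallis} therefore give $\|\theta(f_j,\Phi)\|^2\ll k^{-1}\|\Phi\|^2$ for all $j$ and $\Phi$.

Let $X_+$ be the raising operator, so that $X_+f_{j-1}=\sqrt{j(\kappa+j-1)}f_j$. Its adjoint acts on $\cS(V)$ as the sum of two operators. One acts in $x_1,x_2$ and kills $\Phi_l$, since $(x_1+ix_2)^l$ is harmonic. The other acts in $x_3,x_4,x_5$. Hence $\|(X_+^*)^i\Phi_l\|\ll1$ for $i=1,2$, uniformly in $l$. Now use $\theta(X_+u,\Phi)=\theta(u,X_+^*\Phi)$ once if $j=1$ and twice if $j\ge2$. The term $j=1$ is $O(k^{-2})$, and the others are $O(k^{-3}j^{-2})$.
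\end{proof}

\subsection{The doubled representation}
Give $\R^4=\R^2\oplus\R^2$ (row vectors) the symplectic form $\det(v_1,v_1')-\det(v_2,v_2')$. Let $G'$ be its metaplectic group and $\Gamma'$ the stabilizer of $\Z^4$. The group $H=H_1\times H_1$ maps to $G'$. We write $[H]=\Mp_2(\Z)^2\backslash H$ and $\Delta(h)=(h,h)$.

The Weil representation of $G\times G'$ on $\cS(V^2)$, again called $\omega$, restricts to $\omega\otimes\bar\omega$ on $H$. We view $B\in\cS(V^2)$ as the kernel of an operator, so that $(h_1,h_2)$ sends $B$ to $\omega(h_1)B\omega(h_2)^{-1}$. For $\psi\in C_c^\infty(\Gamma\backslash G)$ define
\begin{equation}\label{e:Theta}
\Theta(g')=\int_{\Gamma\backslash G}\psi(g)\sum_{x,y\in L'}(\omega(g,g')B)(x,y)\,\be_x\be_y^*\,dg\in M_2(\C).
\end{equation}
This transforms on the left under $\Gamma'$ by a unitary representation $\rho'$.

The Heisenberg algebra acts on $\cS(V^2)$ by operators $\cX(n,w)$, bilinear in $n\in V$ and $w\in\R^4$. They satisfy $\omega(g')^{-1}\cX(n,w)\omega(g')=\cX(n,wg')$, and $\cX(n,(0,b;0,a))$ is multiplication by $(n,bx-ay)$.

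Write $w=(w^++w^-,w^+-w^-)$ with $w^\pm\in\R^2$. Let $g_K\in G'$ multiply $w^+$ by $K^{-1/2}$ and $w^-$ by $K^{1/2}$. It commutes with $\Delta(H_1)$, and
\[
(\omega(g_K)B)(x,y)=B(x',y'),\qquad x'+y'=K^{-1/2}(x+y),\quad x'-y'=K^{1/2}(x-y).
\]

\subsection{The test vector}
Regard $\phi$ as a function on $\Gamma\backslash G$, and extend $D_F$ to such functions by lifting the mass of $F$. By the Dixmier--Malliavin theorem \cite{DM}, $\phi$ is a finite sum of convolutions. For the upper bounds we may therefore assume that
\[
\phi(g)=\int_G\psi(gs^{-1})\alpha(s)\,ds,\qquad\psi\in C_c^\infty(\Gamma\backslash G),\quad\alpha\in C_c^\infty(G).
\]
Put $I=\int\psi$. Fix $\nu\in C_c^\infty(\SL_2(\R))$, non-negative and bi-invariant under rotations, with $\nu(1)>0$. Fix $\eta\in C_c^\infty(\R_{>0})$ with $0\le\eta\le1$ and $\eta=1$ on $[\frac12,3]$, and set
\[
\eta_l=K\int_0^\infty\eta(t)e^{-Kt}\frac{(Kt)^l}{l!}\,dt .
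\]
Then $0\le\eta_l\le1$, and $\eta_l\gg1$ for $K\le l\le2K$. From now on $B$ is defined by
\begin{equation}\label{e:B}
\omega(g_K)B=K^{3/2}\sum_{l\ge0}\eta_l\iint\alpha(s)\nu(h)\ \omega(s,h)\Phi_l\otimes\overline{\omega(s,h)\Phi_l}\ ds\,dh .
\end{equation}

\begin{lem}\label{l:B}
The function $B$ stays in a bounded subset of $\cS(V^2)$ as $K\to\infty$. Moreover, suppose that $1\le Q\le K$, and that $w\ne0$ satisfies $|w^-|\ge Q|w^+|$. Then for arbitrary $N$,
\[
B=Q^{-N}B'+\sum_{i=1}^5\cX(e_i,w)B_i,
\]
where $B_i\in\cS(V^2)$ and $B'$ lies in a bounded set independent of $K$, $Q$ and $w$.
\end{lem}
\begin{proof}
We use the Weyl calculus \cite[Chapters 2 and 4]{Fo}. The kernel with symbol $\sigma\in\cS(V^2)$ is $\int_V\sigma(\frac{x+y}2,p)e((x-y,p))\,dp$. Conjugation by $\omega(s,h)$ acts on symbols through the natural linear action of $(s,h)$ on $V^2=V\otimes\R^2$.

The coherent state $\Psi_t=e^{-Kt/2}\sum_l(Kt)^{l/2}(l!)^{-1/2}\Phi_l$ is the translate of $\Phi_0$ in phase space by $\sqrt{Kt}\,X_0$, where $X_0=(e_1,e_2)/\sqrt{2\pi}$. So $\Psi_t\otimes\overline{\Psi_t}$ has symbol $32\exp(-2\pi|X-\sqrt{Kt}X_0|^2)$. Its average over the rotations $\br(\theta)$ is $\sum_le^{-Kt}(Kt)^l\Phi_l\otimes\overline{\Phi_l}/l!$. Hence \eqref{e:B} has symbol $K^{-5/2}\sigma(X/\sqrt K)$, where
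\[
\sigma(X)=32K^5\iiint\alpha(s)\nu(h)\eta(t)\exp\big(-2\pi K|(s,h)^{-1}X-\sqrt tX_0|^2\big)\,ds\,dh\,dt .
\]
Rescaling $p$ shows that $B$ has symbol $\sigma$.

The orbit of $X_0$ under $G\times\SL_2(\R)$ and dilations is open, and it consists of linearly independent pairs. Thus $(s,h,t)\mapsto X'=(s,h)^{-1}X-\sqrt tX_0$ is a submersion wherever $X'$ is small. Insert a smooth cutoff to small $X'$ in the integral. The resulting function is
\[
\sigma_0(X)=\int_{V^2}J(X,X')K^5e^{-2\pi K|X'|^2}dX',
\]
with $J$ smooth, compactly supported and independent of $K$. So $\sigma_0$ has bounded derivatives, and it is supported in a fixed compact set of linearly independent pairs. The difference $\sigma-\sigma_0$ is exponentially small in $K$ in every Schwartz seminorm. This proves the first claim, and reduces the second to $\sigma_0$.

Normalize $|w^-|=1$. On operators, $\cX(e_i,w)$ is the sum of an anticommutator, coming from $w^-$, and a commutator, coming from $w^+$. On symbols it is therefore $\ell_i(X)+\partial_i$. Here $\partial_i$ is a constant vector field of size $O(1/Q)$. The linear forms $\ell_i(x,p)$ are, up to sign, the coordinates of a combination $c_1x+c_2p$ with $|c_1|+|c_2|\asymp1$. So $\sum\ell_i^2\gg1$ on the support of $\sigma_0$. With $\sigma_i=\ell_i\sigma_0/\sum_j\ell_j^2$ we get
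\[
\sigma_0-\sum_i(\ell_i+\partial_i)\sigma_i=-\sum_i\partial_i\sigma_i .
\]
The right side is $Q^{-1}$ times a function with the same properties as $\sigma_0$. Repeat this $N$ times.
\end{proof}

Define
\[
A_F(h_1,h_2)=\int\nu(h)f(h_1h)f(h_2h)^*\,dh,\qquad
\cI_F(\Psi)=K^{1/2}\int_{[H]}\Tr\big(\Psi(hg_K)A_F(h)^*\big)\,dh,
\]
where $\Psi$ is any function of moderate growth on $G'$ that transforms like $\Theta$. Put
\[
p_j=\iint\nu(h)\nu(h')|\langle hf,h'f_j\rangle|^2\,dh\,dh'.
\]
Schur orthogonality gives $p_j\ll1/k$. Also $p_0\gg1/k$, since $|\langle hf,f\rangle|\gg1$ within $k^{-1/2}$ of the rotations. Hence
\begin{equation}\label{e:A}
\text{the }A_F\text{ are pairwise orthogonal, and }\|A_F\|^2=p_0\asymp K^{-1}.
\end{equation}
Finally, set $\mathcal M_F=K^2(\int\alpha)\sum_{j\ge0}\eta_{k+2j}p_j\|\theta(f_j,\Phi_{k+2j})\|^2$.

\begin{lem}\label{l:seesaw}
We have $D_F(\phi)\ll|\cI_F(\Theta)-I\mathcal M_F|+K^{-1}$.
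\end{lem}
\begin{proof}
Note that $\theta(hf,\omega(s,h')\Phi_l)(g)=\theta(h'^{-1}hf,\Phi_l)(gs)$. Insert \eqref{e:B} in \eqref{e:Theta} and expand $h'^{-1}hf$ in the basis $f_j$. Since $\int\phi=I\int\alpha$, we obtain
\[
\cI_F(\Theta)-I\mathcal M_F=K^2\sum_{j\ge0}\eta_{k+2j}p_j\int_{\Gamma\backslash G}\Big(\phi-\int\phi\Big)|\theta(f_j,\Phi_{k+2j})|^2 .
\]
By \eqref{e:oda} and Lemma \ref{l:norms}, the term $j=0$ is $D_F(\phi)$ times a factor $\asymp1$. The other terms add up to $O(1/K)$.
\end{proof}

\section{Reduction of the proof to three period estimates}\label{s:red}

\subsection{Truncation}
Let $w_0=(0,0;0,1)$, and let $\ell_0$ be the Lagrangian plane spanned by $w_0$ and $(0,1;0,0)$. Let $\Theta_{w_0}$ be the part of \eqref{e:Theta} with $y=0$. The part with $x=y=0$ is $I\vartheta_{\ell_0}$, where $\vartheta_{\ell_0}(g')=(\omega(g')B)(0,0)\be_0\be_0^*$.

The stabilizer of $\ell_0$ in $\Gamma'$ acts on the theta series term by term, so $\vartheta_{\ell_0}$ is equivariant under it. The stabilizer of $\R w_0$ is generated by the first copy of $\Mp_2(\Z)$ and by elements that also fix $\ell_0$. So $\Theta_{w_0}$ is equivariant under that group. For primitive $w=w_0\gamma\in\Z^4$ and rational Lagrangian planes $\ell=\ell_0\gamma$, with $\gamma\in\Gamma'$, we may thus define
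\[
\Theta_w(g')=\rho'(\gamma)^{-1}\Theta_{w_0}(\gamma g'),\qquad\vartheta_\ell(g')=\rho'(\gamma)^{-1}\vartheta_{\ell_0}(\gamma g').
\]
Let $|\ell g'|$ be the covolume of the lattice $(\ell\cap\Z^4)g'$ in its span. By the Iwasawa decomposition, $\vartheta_\ell(g')\ll|\ell g'|^{-5/2}$.

Fix $\chi\in C_c^\infty(\R)$ with sufficiently small support and equal to $1$ near $0$. For a parameter $1\le R\le K$ put
\[
\Theta_w^\flat(g')=\Theta_w(g')-I\sum_{\ell\ni w}\chi(|\ell g'|)\vartheta_\ell(g'),\qquad\Xi_w(g')=\chi(R|wg'|)\Theta_w^\flat(g'),
\]
\[
E_1=\sum_{\pm w}\Xi_w,\qquad E_2(g')=I\sum_\ell\chi(|\ell g'|)\vartheta_\ell(g'),\qquad P=\Theta-E_1-E_2 .
\]
Let $U$ be the unipotent radical of the stabilizer of $\R w_0$. It does not change the restriction of a Schwartz function to $y=0$, nor the covolumes of planes containing $w_0$. So $\Xi_{w_0}$ is left $U$-invariant.

\begin{lem}\label{l:trunc}
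Uniformly for $B$ in any bounded subset of $\cS(V^2)$, we have $\Xi_w(g')\ll|wg'|^{-5/2}$ and $P\ll R^{5/2}$. The same bounds hold for derivatives of each fixed order.
\end{lem}
\begin{proof}
Differentiation preserves bounded sets of $B$, and $\log|wg'|$ and $\log|\ell g'|$ have bounded derivatives. So the estimates below apply equally to derivatives.

For the first bound we may take $w=w_0$. We may also take $g'\in U(\ba(y),\ba(Y))c$, with $y\gg1$ and $c$ in a fixed compact set. Then $|wg'|\asymp Y^{-1/2}$ and $|\ell_0g'|\asymp(yY)^{-1/2}$. Since $\psi$ has compact support,
\begin{equation}\label{e:cusp}
\Theta_{w_0}(g')=I\vartheta_{\ell_0}(g')+O(Y^{5/4}y^{-N})
\end{equation}
for arbitrary $N$. The other planes containing $w_0$ correspond to the primitive $v\in\Z^2$ other than $\pm(0,1)$. Their covolumes are $\asymp Y^{-1/2}|v\ba(y)|$, and $\sum_v|v\ba(y)|^{-5/2}\ll1$. Also $(1-\chi(|\ell_0g'|))\vartheta_{\ell_0}(g')\ll1$. Hence $\Theta_w^\flat(g')\ll|wg'|^{-5/2}$ whenever $|wg'|\ll1$, which proves the first bound.

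For the second, reduction theory lets us take $g'=(\ba(t_1^2),\ba(t_2^2))c$, with $t_2\gg t_1\gg1$ and $c$ in a fixed compact set. The lattice $\Z^4g'$ has an almost orthogonal basis of lengths $\asymp t_2^{-1},t_1^{-1},t_1,t_2$. It follows that $|wg'|\gg1$ if $w\notin\ell_0$. Looking at Pl\"ucker coordinates, we also see that $|\ell g'|\gg1$ if $w_0\notin\ell$. As $\chi$ has small support, such $w$ and $\ell$ do not contribute, and
\[
P=(\Theta-\Theta_{w_0})+(1-\chi(R|w_0g'|))\Theta_{w_0}^\flat-\sum_{\pm w\in\ell_0,\ w\ne\pm w_0}\Xi_w .
\]
The first term consists of the summands of \eqref{e:Theta} with $y\ne0$, so it is $O(1)$. The second is $O(R^{5/2})$.

The last sum has $O(t_1t_2)$ non-zero terms, each with $|wg'|\gg1/t_1$. It is $O(1)$ if $t_2$ is bounded. If $t_2$ is large, then $\Theta_w^\flat=\Theta_w-I\vartheta_{\ell_0}$, because $\ell_0$ is the only plane containing both $w$ and $w_0$. We have $|wg'|/|\ell_0g'|\gg t_2$. So \eqref{e:cusp}, transported to the flag $\R w\subset\ell_0$, gives $\Xi_w\ll t_1^{5/2}t_2^{-2N}$. The sum is again $O(1)$.
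\end{proof}

As a linear functional of $B$, the value $\Xi_w(g')$ vanishes on the image of each $\cX(n,wg')$. Indeed, $\Xi_{w_0}(g')$ depends only on the restriction of $\omega(g')B$ to $y=0$. Lemmas \ref{l:B} and \ref{l:trunc} therefore give, for arbitrary $N$,
\begin{equation}\label{e:decay}
\Xi_w(g')\ll Q^{-N}|wg'|^{-5/2}\qquad\text{if }|(wg')^-|\ge Q|(wg')^+|\text{ and }1\le Q\le K .
\end{equation}

\subsection{Main results on periods}
\begin{prop}\label{p:P}
We have $\sum_{F\in\cF(K)}|\cI_F(P)|^2\ll R^5$. Moreover $\cI_F(P)\ll R^{5/2}K^{-\delta_0}$ for an absolute constant $0<\delta_0<1$.
\end{prop}
\begin{prop}\label{p:E2}
We have
\[
\cI_F(E_2)-I\mathcal M_F\ll\frac1K\int_\R|L(\tfrac12+it,\pi_F)|\frac{dt}{(1+|t|)^{10}}.
\]
\end{prop}
\begin{prop}\label{p:E1}
We have $\sum_{F\in\cF(K)}|\cI_F(E_1)|^2\ll K^\eps$ and $\cI_F(E_1)\ll K^\eps R^{-1/2}$.
\end{prop}

We shall use the spectral large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI}. Since $L(1,\mathrm{sym}^2\pi_F)\ll k^\eps$, it gives
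\begin{equation}\label{e:DI}
\sum_{F\in\cF(K)}\Big|\sum_{n\le N}a_n\lambda_F(n)\Big|^2\ll(KN)^\eps(K^2+N)\sum_{n\le N}|a_n|^2 .
\end{equation}

\begin{proof}[Proof of Theorems \ref{t:main}(i) and \ref{t:each}, assuming the propositions]
The approximate functional equation and \eqref{e:DI} give $\sum_F|L(\frac12+it,\pi_F)|^2\ll K^{2+\eps}(1+|t|)^2$. Take $R=1$. Lemma \ref{l:seesaw} and the three propositions then yield $\sum_F|D_F(\phi)|^2\ll K^\eps$, which is Theorem \ref{t:main}(i).

For a single $F$, use the convexity bound in Proposition \ref{p:E2}. We get
\[
D_F(\phi)\ll R^{5/2}K^{-\delta_0}+K^\eps R^{-1/2}+K^{-1/2+\eps}.
\]
With $R=K^{\delta_0/3}$ this gives Theorem \ref{t:each} for any $\delta<\delta_0/6$. The statement for bounded continuous functions follows because all the measures involved have total mass one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:density}]
Fix $\eps>0$ and a compact set $\mathcal C\subset Y_2$. Lift a smooth $\phi$ supported in $\mathcal C$ to a compactly supported function on $\mathbb H_2\subset\R^6$, and expand it in a Fourier series. This writes $\phi=\sum_{n\in\Z^6}a_n\phi_n$ with $a_n$ rapidly decreasing. The $\phi_n$ depend only on $\mathcal C$, have a common compact support, and have derivatives of polynomial size in $n$.

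By Theorem \ref{t:main}(i) and the uniform boundedness principle, $\sum_{F\in\cF(K)}|D_F(\phi_n)|^2\ll K^\eps(1+|n|)^A$ for some $A$. Hence $X(F)=\sum_n(1+|n|)^{-A-7}|D_F(\phi_n)|^2$ is at most $k^{-2+2\eps}$ on a set of density one. By Cauchy's inequality, $|D_F(\phi)|^2\ll_\phi X(F)$. Now let $\eps$ and $\mathcal C$ run through countable families. Given countably many sets of density one, there is a set of density one contained in each of them up to finitely many elements.
\end{proof}

\section{Proof of Proposition \ref{p:P}}\label{s:P}
The first assertion is Bessel's inequality, by \eqref{e:A} and Lemma \ref{l:trunc}. For the second we need the following standard fact, whose proof is the thickening argument of \cite{EM}.

\begin{lem}\label{l:equi}
There are absolute constants $\delta_1>0$ and $N_1$ with the following property. If $\Psi$ is a smooth function on $\Gamma'\backslash G'$ whose derivatives of order at most $N_1$ are bounded by $1$, then
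\[
\int_{[H]}\Psi(hg_K)\,dh=\int_{\Gamma'\backslash G'}\Psi+O(K^{-\delta_1}).
\]
\end{lem}
\begin{proof}
Conjugation by $(1,-1)$ is an involution of $\Sp_4(\R)$ which has fixed group $\SL_2(\R)^2$ and inverts $g_K$. So $\mathrm{Lie}(H)$ has a complement $\mathfrak c$ inside the sum of the eigenspaces of $\mathrm{Ad}(g_K^{-1})$ with eigenvalue at most $1$.

Let $r>0$ be small. Cut off $[H]$ smoothly at height $1/r$, which removes measure $O(r)$. Then replace $h$ by $h\exp X$, and average against a bump function on the $r$-ball of $\mathfrak c$. Since $h\exp(X)g_K=hg_K\exp(O(r))$, these steps change the integral by $O(r)$. The result is the inner product of $\Psi(\cdot\,g_K)$ with a smooth function on $\Gamma'\backslash G'$. That function has integral $1+O(r)$ and Sobolev norms $r^{-O(1)}$. By the decay of matrix coefficients for $\Sp_4(\R)$ \cite{Oh}, the inner product is $\int\Psi+O(r+r^{-O(1)}K^{-c})$ for some $c>0$. Take $r$ to be a small negative power of $K$.
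\end{proof}

Divide $P$ by $R^{5/2}$, so that all its derivatives are $O(1)$. For $X\in\mathfrak{sl}_2$ we have $\mathrm{Ad}(g_K^{-1})(X,0)=KX^\circ+O(1)$, where $X^\circ$ sends $(w^+,w^-)$ to $(0,\frac12w^+X)$. The $X^\circ$ form an abelian Lie algebra $\mathfrak n\cong\R^3$. Let $\Omega$ be the Casimir operator of the first factor of $H$. For smooth $\Psi$ on $G'$ it follows that
\begin{equation}\label{e:cas}
K^{-2}\Omega\big(\Psi(\cdot\,g_K)\big)=(\mathcal C\Psi+K^{-1}\mathcal D_K\Psi)(\cdot\,g_K).
\end{equation}
Here $\mathcal C\in\mathrm{Sym}^2\mathfrak n$ is fixed, and $\mathcal D_K$ has order two and bounded coefficients. Also $\Omega A_F=\lambda K^2A_F$, with $\lambda$ real and $|\lambda|\asymp1$.

Decompose $L^2(\Gamma'\backslash G',\rho')$ spectrally under $\exp\mathfrak n$. Then $\mathcal C$ becomes multiplication by a real quadratic form $\mathcal C(\xi)$ on $\mathfrak n^*$. Let $T$ be large. Fix a smooth function $0\le\beta_0\le1$, supported in $[-1,1]$ and equal to $1$ near $0$. Let $P_2$ be the result of applying to $P$ the multiplier
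\[
\frac{1-\beta_0(T(\mathcal C(\xi)-\lambda))}{\mathcal C(\xi)-\lambda}\,\beta_0\Big(\frac{|\xi|^2}{T^2}\Big),
\]
and put $P_1=P-(\mathcal C-\lambda)P_2$. The multiplier is convolution along $\exp\mathfrak n$ with a Schwartz function whose absolute moments are $T^{O(1)}$. So the derivatives of $P_1$ and $P_2$ of any fixed order are bounded by $T^{O(1)}$. Use \eqref{e:cas} and integrate by parts. Then apply Cauchy's inequality, \eqref{e:A}, and Lemma \ref{l:equi} for $|P_1|^2$. This gives
\begin{equation}\label{e:P1}
\cI_F(P)\ll\|P_1(\cdot\,g_K)\|_{L^2([H])}+T^{O(1)}K^{-1}\ll\|P_1\|+T^{O(1)}(K^{-\delta_1/2}+K^{-1}),
\end{equation}
where $\|\cdot\|$ is the norm on $\Gamma'\backslash G'$.

Let $\Pi$ be the spectral projection to the shell $|\mathcal C(\xi)-\lambda|\le1/T$. The part of $P$ with $|\xi|\gg T$ has norm $O(1/T)$, so $\|P_1\|\le\|\Pi P\|+O(1/T)$. Conjugation by $g_t$ dilates $\mathfrak n$ by $t^{-1}$. Take $t_j=1+cj/T$ for $0\le j<T^{2/3}$, with $c$ a large constant. Since $|\lambda|\asymp1$, the projections $\Pi_j=g_{t_j}\Pi g_{t_j}^{-1}$ belong to disjoint shells. Hence $\|\Pi_jP\|\ll T^{-1/3}$ for some $j$. For that $j$,
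\[
\|\Pi P\|=\|\Pi_jg_{t_j}P\|\le\|\Pi_jP\|+\|g_{t_j}P-P\|\ll T^{-1/3}.
\]
Taking $T$ to be a small power of $K$ in \eqref{e:P1} completes the proof.\qed

\section{Proof of Proposition \ref{p:E2}}\label{s:E2}
The series $E(g',s)=\sum_\ell|\ell g'|^{-s}\vartheta_\ell(g')$ converges for $\Re s>\frac12$. It is a Siegel Eisenstein series on $G'$, and its section at $s=0$ is the Siegel--Weil section of $B$. By Mellin inversion,
\[
E_2=\frac I{2\pi i}\int_{(1)}\widetilde\chi(s)E(\cdot,s)\,ds .
\]
Here $\widetilde\chi$ decays rapidly on vertical lines, and its only pole is simple, at $s=0$, with residue $1$.

Let $\ell_\Delta=\{w^-=0\}$, and let $\Lambda(g')=\int_V(\omega(g')B)(x,x)\,dx$ be the trace of $\omega(g')B$. The basic identity of the doubling method \cite{PSR,Li} gives
\begin{equation}\label{e:doubling}
\cI_F(E(\cdot,s))=Z_F(s)\,K^{1/2}\int_{\SL_2(\R)}\Lambda((h,1)g_K)\,|\ell_\Delta(h,1)g_K|^{-s}\,\overline{m_F(h)}\,dh,
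\end{equation}
where $m_F(h)=\int\nu(h')\langle hh'f,h'f\rangle\,dh'$ and $Z_F(s)$ is as in \eqref{e:rallis}.

At an odd prime $p$, the local factor of $Z_F(s)$ is $L_p(\frac32+s,\pi_F)/\zeta_p(4+2s)$ \cite{Li}. At $p=2$ the local representation is tempered, by Deligne's bound, and the vectors have a fixed type under the maximal compact subgroup. The Cartan decomposition then bounds the local integral by $O(\sum_{n\ge0}(n+1)2^{-n(3/2+\Re s)})$. So $Z_F(s)$ is holomorphic for $\Re s\ge-1$, and there $Z_F(s)\ll|L(\frac32+s,\pi_F)|$.

Next we bound the archimedean integral. The functional $\Lambda(g')$ is $O(|\ell_\Delta g'|^{-5/2})$ on bounded sets of $B$. It vanishes on the image of $\cX(n,w)$ for $w\in\ell_\Delta g'$, since commutators have trace zero. The plane $\ell_\Delta(h,1)g_K$ consists of the vectors with $w^+=K^{-1/2}v(h+1)$ and $w^-=K^{1/2}v(h-1)$, for $v\in\R^2$. One of these has $|w^-|\gg K\min(1,\|h-1\|)|w^+|$. By Lemma \ref{l:B},
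\[
\Lambda((h,1)g_K)\ll|\ell_\Delta(h,1)g_K|^{-5/2}\big(1+K\min(1,\|h-1\|)\big)^{-10}.
\]
Moreover $|\ell_\Delta(h,1)g_K|\gg1/K$, and both $\sup|m_F|$ and $\int|m_F|$ are $O(1)$. So the integral in \eqref{e:doubling} is holomorphic for $-1\le\Re s\le1$, and it is $O(K^{5/2+\Re s}K^{-3})$. Thus
\[
\cI_F(E(\cdot,s))\ll K^{\Re s}|L(\tfrac32+s,\pi_F)|\qquad(-1\le\Re s\le1).
\]
By \eqref{e:B} and \eqref{e:rallis}, the value of \eqref{e:doubling} at $s=0$ is $\mathcal M_F$. Moving the contour to $\Re s=-1$ proves the proposition.\qed

\section{Proof of Proposition \ref{p:E1}}\label{s:E1}
The arithmetic input is the following estimate.

\begin{prop}\label{p:sieve}
There is an absolute constant $N_2$ with the following property. Let $\cU\in\cH$ be smooth, with derivatives of order at most $N_2$ bounded by $1$. Let $a,b$ be positive integers, let $M\ge\frac12$ satisfy $a^2b^2M\le K^3$, and let $\mathcal J\subset[M,2M]$ be an interval. Put
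\[
S_F=\sum_{m\in\mathcal J}\cU_m(1/M)\,c_F(a^2m)c_F(b^2m).
\]
Then $S_F\ll K^\eps(KM)^{1/2}$ and $\sum_{F\in\cF(K)}|S_F|^2\ll K^\eps(K^2M^{1/2}+KM)$.
\end{prop}

\subsection{Unfolding}
We first deduce Proposition \ref{p:E1} from Proposition \ref{p:sieve}. We have
\[
\cI_F(E_1)=K^{1/2}\int\nu(h_0)\int_{[H]}f(h_1)^*E_1(hg_K\Delta(h_0)^{-1})f(h_2)\,dh\,dh_0 .
\]
The orbits of $\SL_2(\Z)^2$ on primitive vectors are represented by $w=(0,b;0,a)$, with $a,b\ge0$ coprime. If $ab=0$, then $\Xi_w$ is left invariant under $\bn(\R)$ in one factor. That orbit contributes nothing, since $f$ is cuspidal.

For $a,b\ge1$ we unfold to $(\bn(\Z)\backslash\SL_2(\R))^2$ and use the coordinates
\[
h_1=\bn(x_1)\ba(y/a^2)\br(\theta),\qquad h_2=\bn(x_2)\ba(ye^{s/K}/b^2)\br(\theta+t/K),\qquad|t|\le\pi K .
\]
Up to a constant, the Haar measure is $(ab)^2K^{-2}e^{-s/K}y^{-3}\,dx_1\,dx_2\,dy\,d\theta\,ds\,dt$.

Let $\widetilde w=whg_K\Delta(h_0)^{-1}$. If $|s|+|t|>K^\eps$, then $|\widetilde w^-|\gg K^\eps|\widetilde w^+|$, so \eqref{e:decay} applies. The Haar measure pushes forward to a constant times $(ab)^{-2}d\widetilde w$. The function $|\widetilde w|^{-5/2}$ is integrable on bounded subsets of $\R^4$, and $\sup|f|\ll K^{O(1)}$. So this region contributes $O(K^{-100})$ in total.

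Suppose now that $|s|+|t|\le K^\eps$. Choose integers with $ab'-a'b=1$, and let $\gamma_{a,b}\in\Gamma'$ act on $\cS(V^2)$ by $B(x,y)\mapsto B(ax+a'y,bx+b'y)$. Then $w=w_0\gamma_{a,b}$, and $\rho'(\gamma_{a,b})^{-1}$ sends $\be_m\be_0^*$ to $\be_{a^2m}\be_{b^2m}^*$. With $Y=Ky/(ab)^2$ we have
\[
\gamma_{a,b}\big(\bn(x_1)\ba(y/a^2),\bn(x_2)\ba(y/b^2)\big)g_K\gamma_{1,1}^{-1}\in U\cdot\big(\bn(a^2x_1-b^2x_2)\ba(y/K),\ \ba(Y)\big).
\]
To check this, apply both sides to a Schwartz function and evaluate at $(\xi,0)$. Put
\[
u=\gamma_{1,1}\,g_K^{-1}\big(1,\ba(e^{s/K})\br(t/K)\big)g_K\,\Delta(\br(\theta)h_0^{-1}),
\]
whose matrix entries are $O(K^\eps)$. Define $\cU^Y\in\cH$ by
\[
\Xi_{w_0}\big((h,\ba(Y))u\big)=Y^{5/4}\,\cU^Y(h)\be_0^* .
\]
By Lemma \ref{l:trunc}, its derivatives in $h$ and $\log Y$ of any fixed order are $O(K^\eps)$. It vanishes unless $Y\gg R^2K^{-\eps}$.

Integrate over $x_1$ and $x_2$, and substitute $y=K\tau/m$ in the $m$-th term. Apart from a bounded factor, the integrand of $\cI_F(E_1)$ for fixed $a,b,s,t,\theta,h_0$ becomes
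\[
\frac1{K(ab)^{3/2}}\int_0^\infty W(K\tau)W(K\tau e^{s/K})\sum_{m>0}\frac{c_F(a^2m)c_F(b^2m)}{m^{1/4}}\ \cU_m^{K^2\tau/(a^2b^2m)}\Big(\frac\tau m\Big)\frac{d\tau}{\tau^{7/4}} .
\]
The part of the integral outside a fixed interval $\tau\asymp1$ is exponentially small in $K$. On that interval the sum is restricted to $a^2b^2m\ll K^{2+\eps}R^{-2}$. Also $\int W(K\tau)W(K\tau e^{s/K})\,d\tau/\tau\le1$. So it suffices to bound the supremum over $\tau\asymp1$ of the sum over $m$.

Split this sum into ranges $m\sim M$. The coefficient of $c_F(a^2m)c_F(b^2m)$ is $M^{-1/4}\mathcal V_m^{\tau,m/M}(1/M)$, where
\[
\mathcal V^{\tau,\xi}(h)=\xi^{-1/4}\,\cU^{K^2\tau/(a^2b^2M\xi)}(h\ba(\tau/\xi)).
\]
The derivatives of this function in $h$, $\tau$ and $\xi$ are $O(K^\eps)$. Apply the fundamental theorem of calculus in $\tau$ and in $\xi$. The supremum is then at most $K^\eps M^{-1/4}$ times an average of sums $|S_F|$ as in Proposition \ref{p:sieve}. Neither the averaging measure nor the functions $\cU$ depend on $F$.

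Finally, sum over $a,b,M$ and integrate over $s,t,\theta,h_0$. With maxima taken over $M\ll K^{2+\eps}R^{-2}$, Proposition \ref{p:sieve} and Minkowski's inequality give
\[
\cI_F(E_1)\ll K^{-1+\eps}\max M^{-1/4}(KM)^{1/2}\ll K^\eps R^{-1/2},
\]
\[
\sum_F|\cI_F(E_1)|^2\ll K^{-2+\eps}\max\big(K^2+KM^{1/2}\big)\ll K^\eps .
\]
This proves Proposition \ref{p:E1}, given Proposition \ref{p:sieve}.

\subsection{Fourier coefficients of a bounded function}
Keep the hypotheses of Proposition \ref{p:sieve}. For a negative discriminant $D$ with $|D|/4\in\mathcal J$, put $\beta(D)=\cU_{|D|/4}(1/M)$. For all other integers put $\beta(D)=0$. Let $\beta_l=(\sum_d|\beta(l^2d)|^2)^{1/2}$.

\begin{lem}\label{l:beta}
We have $\sum_l\beta_l\ll K^\eps$. Moreover $\sum_{|D|\le X}\beta(D)e(Dx)\ll K^\eps$, uniformly in $X$ and $x\in\R$.
\end{lem}
\begin{proof}
The second sum is a partial sum of the Fourier series of a bounded function, namely the sum of the two components of $\cU(\bn(-4x)\ba(1/M))$. It is therefore $O(\log K)$.

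For the first, let $T_v$, for odd $v$, be the normalized Hecke operators on $\cH$, so that $T_vf=\lambda_F(v)f$. They commute with $H_1$. Write $l=2^il'$ with $l'$ odd, and let $m=4^{i-1}|d|$. As in \eqref{e:KZ}, their action on Fourier coefficients gives, for every smooth $u\in\cH$,
\begin{equation}\label{e:hecke}
u_{l'^2m}(y)=\frac1{l'}\sum_{rv=l'}\frac{\mu(r)\chi_d(r)}{\sqrt r}(T_vu)_m(l'^2y).
\end{equation}
The residual spectrum of $\cH$ is generated by the conjugate of Jacobi's theta function, and has no Fourier coefficients with $m>0$. So we may replace $\cU$ by its projection $u$ to the orthogonal complement of the residual spectrum.

On the continuous spectrum, $T_v$ is bounded by the divisor function. Each cuspidal constituent of $\cH$ is generated, up to conjugation, by a holomorphic form or a Maass form of weight $\frac12$ in Kohnen's plus space. By the Shimura correspondence \cite{Ko1,KaS,DIT}, its eigenvalues $\lambda(v)$ are those of a cusp form for $\SL_2(\Z)$ with comparable archimedean parameter. The Rankin--Selberg bound gives $\sum_{v\le X}|\lambda(v)|^2\ll X$, with polynomial dependence on that parameter. Let $\|\cdot\|_{(2)}$ be the $L^2$ Sobolev norm of order two. If $N_2$ is large enough, it follows that
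\begin{equation}\label{e:RS}
\sum_{v\le X}\|T_vu\|_{(2)}^2\ll X^{1+\eps}.
\end{equation}

For $y\ll1$ and any smooth $u'\in\cH$ we have
\[
\sum_m|u'_m(y)|^2=\int_0^1|u'(\bn(x)\ba(y))|^2dx\ll\|u'\|_{(2)}^2 .
\]
This follows from the Sobolev inequality in the directions $\ba$ and $\br$, because the strip between heights $y$ and $2y$ covers the modular surface $O(1/y)$ times. Only $l\ll\sqrt M$ occur, so \eqref{e:hecke} gives $\beta_l\ll l'^{-1}\sum_{v\mid l'}\|T_vu\|_{(2)}$. Sum this over $i$ and $l'$, using \eqref{e:RS}.
\end{proof}

\subsection{Proof of Proposition \ref{p:sieve}}
By \eqref{e:KZ} and Deligne's bound,
\[
S_F\ll K^\eps\sum_l\sum_{r\mid abl^2}\frac1{\sqrt r}\Big|\sum_d\beta(l^2d)\chi_d(r)L(\tfrac12,\pi_F\otimes\chi_d)\Big| .
\]
The root number is $+1$. By the approximate functional equation, the $L$-value equals
\[
\frac1{\pi i}\int_{(\eps)}\frac{\Gamma(k-1+z)}{\Gamma(k-1)}\Big(\frac{|d|}{2\pi}\Big)^z\sum_{n\le K^{1+\eps}M}\frac{\lambda_F(n)\chi_d(n)}{n^{1/2+z}}\,e^{z^2}\frac{dz}z+O(K^{-100}).
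\]
The ratio of Gamma functions is $O(K^\eps)$. So it suffices to treat each $z$ with polynomial dependence on $|z|$, and we suppress this dependence. We absorb $|D|^z$ into $\beta(D)$. By partial summation, Lemma \ref{l:beta} remains valid.

Factor the summation variable as $n_2n$. Here $n$ is odd, squarefree and coprime to $n_2$, and $n_2$ is a power of $2$ times a squarefull number. Write $\sum^\flat$ for a sum over odd squarefree integers, and put $\mathcal G_l(j)=\sum_d\beta(l^2d)\chi_d(j)$. We must bound, for dyadic $N\le K^{1+\eps}M$,
\begin{equation}\label{e:SF}
\sum_l\sum_{r\mid abl^2}\sum_{n_2\le K^5}\frac1{\sqrt{rn_2}}\Big|\sideset{}{^\flat}\sum_{n\sim N}\frac{\xi_n\lambda_F(n)}{\sqrt n}\mathcal G_l(rn_2n)\Big|,
\end{equation}
where $|\xi_n|\le1$ and $\xi_n$ does not depend on $F$. Define
\[
\mathcal N_l(j)=\Big(\frac1N\sideset{}{^\flat}\sum_{n\sim N}|\mathcal G_l(jn)|^2\Big)^{1/2},\qquad
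\mathcal N=\sum_l\sum_{r\mid abl^2}\sum_{n_2\le K^5}\frac{\mathcal N_l(rn_2)}{\sqrt{rn_2}} .
\]
We claim that
\begin{equation}\label{e:claim}
\mathcal N\ll K^\eps\min\big(1+\sqrt{M/N},\ M^{1/4}\big).
\end{equation}
Granting this, Cauchy's inequality bounds \eqref{e:SF} by $K^\eps\sqrt N\mathcal N\ll K^\eps(KM)^{1/2}$. By Minkowski's inequality and \eqref{e:DI}, the sum over $F$ of the square of \eqref{e:SF} is
\[
\ll K^\eps(K^2+N)\mathcal N^2\ll K^\eps(K^2M^{1/2}+N+M).
\]
These are the two assertions of the proposition.

It remains to prove \eqref{e:claim}. Heath-Brown's quadratic large sieve \cite{HB} states that
\[
\sideset{}{^\flat}\sum_{n\le N}\Big|\sum_{|d|\le X}a_d\chi_d(n)\Big|^2\ll(NX)^\eps(N+X)\sum_d|a_d|^2 .
\]
It gives, uniformly in $j$,
\begin{equation}\label{e:HB}
\mathcal N_l(j)\ll K^\eps\beta_l\big(1+l^{-1}\sqrt{M/N}\big).
\end{equation}
Since $\sum n_2^{-1/2}\ll K^\eps$, the first bound in \eqref{e:claim} follows from Lemma \ref{l:beta}.

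Put $l_0=M^{1/4}N^{-1/2}$. By \eqref{e:HB}, the terms with $l>l_0$ contribute $O(K^\eps M^{1/4})$ to $\mathcal N$. Let $\mathcal R$ be the set of integers congruent to $1,5,8,9,12$ or $13$ modulo $16$. For $l\le l_0$, detect fundamental discriminants by writing
\[
\mathcal G_l(j)=\sum_{c\text{ odd}}\mu(c)\sum_{D\in\mathcal R,\ c^2\mid D}\beta(l^2D)\chi_D(j).
\]

Consider first the terms with $cl>l_0$. Write $D=v^2d$ with $v$ odd, so that $c\mid v$. These terms contribute at most $K^\eps\sum_{v>l_0/l}\mathcal N_{vl}(j)$ to $\mathcal N_l(j)$. By \eqref{e:HB} and Lemma \ref{l:beta}, their total contribution to $\mathcal N$ is again $O(K^\eps M^{1/4})$.

There are $O(K^\eps l_0)$ pairs with $cl\le l_0$. Let $j^*$ be the product of the odd primes dividing $j$ to an odd power. Then $\chi_D(j)$ is the product of $(\frac D{j^*})$, the indicator function of $(D,j)=1$, and a function of $D$ modulo $8$. Expand the first factor by Gauss sums and the second by M\"obius inversion. Detect all congruence conditions on $l^2D$, including divisibility by $l^2$, with additive characters. The coefficients in the resulting expansion have absolute sum $O(K^\eps\sqrt{j^*})$. By Lemma \ref{l:beta}, the sum over $D$ is $O(K^\eps\sqrt{j^*})$.

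For $j=rn_2n$ we have $j^*\ll rn_2^*N$. Also $\sum_{n_2\le K^5}(n_2^*/n_2)^{1/2}\ll K^\eps$. So these terms contribute $O(K^\eps l_0\sqrt N)=O(K^\eps M^{1/4})$. This proves \eqref{e:claim}.\qed

\section{The lower bound}\label{s:lower}
We prove Theorem \ref{t:main}(ii). Kohnen's Petersson formula for the plus space (\cite{Ko2}; see \cite[\S2]{BC}) has the form
\begin{equation}\label{e:pet}
\frac{C_4}{k-\frac32}\sum_{F\in\cF_k}c_F(m)c_F(n)=\delta_{m=n}+i^k\sum_{c\ge1}\mathcal K(m,n;c)J_{k-3/2}\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{equation}
Here $\mathcal K(m,n;c)$ is a Kloosterman sum divided by its modulus. It is $O(1)$ and does not depend on the even integer $k$. We need a simple case of a familiar estimate for averages of Bessel functions.

\begin{lem}\label{l:bessel}
Let $u\in C_c^\infty((1,2))$. For $0<x\le K^2$,
\[
\sum_{k\text{ even}}i^ku(k/K)J_{k-3/2}(x)\ll x^2K^{-4}.
\]
The implied constant depends only on bounds for finitely many derivatives of $u$.
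\end{lem}
\begin{proof}
For $x\le1$ this follows from the power series of the Bessel function. For $x\ge1$ use Schl\"afli's formula, which for even $k$ reads
\[
J_{k-3/2}(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(k-3/2)t-ix\sin t}dt-\frac1\pi\int_0^\infty e^{-(k-3/2)t-x\sinh t}dt .
\]
The second integral leads to a smooth alternating sum over $k$, and contributes $O(K^{-10})$. In the first, Poisson summation localizes $t$ near $\pm\pi/2$. Up to $O(K^{-10})$, it leaves bounded multiples of the two integrals
\[
\int_\R\widehat u(v)e^{i\varphi(v)}dv,\qquad\varphi(v)=\pm x\cos(2\pi v/K)+3\pi v/K .
\]
The eighth derivative of $e^{i\varphi}$ is $O((1+|v|)^8x^4K^{-8})$. All moments of $\widehat u$ vanish, because $u$ vanishes near $0$. By Taylor's theorem the integrals are $O(x^4K^{-8})$.
\end{proof}

Let $S=\mathrm{diag}(1,-1)$. Fix a smooth, non-negative, compactly supported function $h$ on the cone of positive definite matrices, equal to $1$ near the identity. For a large constant $\lambda$, define
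\[
\phi_0(Z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}e(\Tr(S\Re\gamma Z))\,h\big(\lambda(4\pi\Im\gamma Z)^{-1}\big),
\]
where $\Gamma_\infty$ is the group of integral translations. This is one of the Poincar\'e series of \cite[\S2]{JLS}. It lies in $C_c^\infty(Y_2)$ and has mean zero.

Unfold it, and use \eqref{e:maass}, \eqref{e:norm} and Siegel's Gamma integral. This gives
\begin{equation}\label{e:shift}
(k-1)(k-2)L(\tfrac32,\pi_F)D_F(\phi_0)=\frac{C_5}{k-\frac32}\sum_{T,\,T+S>0}R_F(T)R_F(T+S)\mathcal W_k(T),
\end{equation}
where $T$ runs over $\Lambda_2$ and, with $T'=T+S/2$,
\[
\mathcal W_k(T)=\Big(\frac{\sqrt{\det T\det(T+S)}}{\det T'}\Big)^{k-3/2}\ \frac{\int_{Y>0}h(\lambda(4\pi Y)^{-1})(\det Y)^{k-3}e^{-4\pi\Tr(T'Y)}dY}{\int_{Y>0}(\det Y)^{k-3}e^{-4\pi\Tr(T'Y)}dY}.
\]
The first factor is at most $1$. The second is exponentially small unless $T/k$ lies in a compact subset of the cone. Laplace's method gives
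\[
\mathcal W_k(T)=h(\lambda T/k)+\sum_{i=1}^9k^{-i}h_i(T/k)+O_\lambda\big(k^{-10}(1+\|T\|/k)^{-10}\big),
\]
where the $h_i$ are smooth and supported in the support of $h(\lambda\,\cdot)$. The convexity bound in \eqref{e:KZ} gives $R_F(T)\ll k+\|T\|$. So the error term contributes $O_\lambda(k^{-6})$ to \eqref{e:shift}.

Fix a non-zero, non-negative $u_0\in C_c^\infty((1,2))$. Multiply \eqref{e:shift} by $u_0(k/K)$ and sum over $F\in\cF(K)$. Open $R_F(T)$ and $R_F(T+S)$ by \eqref{e:maass}, with variables $j$ and $j'$. Then apply \eqref{e:pet} with $m=\det T/j^2$ and $n=\det(T+S)/j'^2$. We take $K$ large in terms of $\lambda$.

Consider the diagonal $m=n$. The integers $j,j'$ are coprime and both divide $\Tr\,T$, so $jj'\ll K$. Also $m=n$ forces $j/j'=1+O_\lambda(1/K)$. Together these imply $j=j'=1$. Since $\det(T+S)-\det T=T_{22}-T_{11}-1$, the diagonal consists of the $T$ with $T_{22}=T_{11}+1$. So the term $h(\lambda T/k)$ contributes $\gg K^3\lambda^{-2}$ on the diagonal.

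Off the diagonal, apply Lemma \ref{l:bessel} to $u(\xi)=u_0(\xi)h(\lambda T/(K\xi))$, whose derivatives are bounded independently of $\lambda$ and $T$. The argument of the Bessel function is $O(K^2/(\lambda^2jj'c))$, which is at most $K^2$ when $\lambda$ is large. There are $O(K^3\lambda^{-3})$ matrices $T$, so the contribution is
\[
\ll\frac{K^3}{\lambda^3}\sum_{j,j',c}\frac{\sqrt{jj'}}{(\lambda^2jj'c)^2}\ll\frac{K^3}{\lambda^7}.
\]
In the same way, the terms $k^{-i}h_i$ contribute $O_\lambda(K^2)$ on and off the diagonal.

Now fix $\lambda$ large enough. We obtain
\[
\sum_{F\in\cF(K)}u_0(k/K)(k-1)(k-2)L(\tfrac32,\pi_F)D_F(\phi_0)\gg K^3 .
\]
Since $L(\frac32,\pi_F)\ll1$, it follows that $\sum_{F\in\cF(K)}|D_F(\phi_0)|\gg K$. This proves Theorem \ref{t:main}(ii).\qed

\end{document}
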